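\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem*{Corollary}{Corollary}
\newtheorem*{Proposition}{Proposition}
\newtheorem*{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newtheorem*{Example}{Example}

\newcommand{\real}{\mathbb{R}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Generic volume-expanding dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that virtually expanding maps are open and dense among the $C^r$ volume-expanding self-covering maps of a closed manifold, for $2\le r\le\infty$, as predicted by Tsujii. Thus the Perron-Frobenius operator of a generic volume-expanding map is quasi-compact on Sobolev spaces of positive order. We determine the exact range of these orders and the essential spectral radius. We also show that exponential mixing holds on an open and dense set of non-invertible volume-preserving covering maps.
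\end{abstract}

\maketitle

\section{Introduction}
A map that expands volume may contract some directions, and its Perron-Frobenius operator may then make densities rougher instead of smoother. Tsujii \cite{T23} found a condition that rules this out. He called a $C^\infty$ covering map \emph{virtually expanding} if every covector is expanded in a certain average over its backward orbits, and proved that the Perron-Frobenius operator of such a map is quasi-compact on a Sobolev space of positive order. The condition concerns the relative position of all the inverse branches at every point, and it is hard to verify. It implies expansion of volume. Tsujii predicted that the converse is true for generic partially hyperbolic maps, and even without partial hyperbolicity \cite[Remark 2]{T23}.

In this paper we prove the stronger prediction, in every dimension and in every $C^r$ topology with $2\le r\le \infty$. More precisely, virtual expansion requires a sum over inverse branches to be small. We show that, on an open and dense set of maps, it is enough that \emph{each single term} of the sum be small. This replaces the hypothesis of Tsujii's theorem by a condition on individual orbits, which is also necessary for the conclusion. For volume-preserving maps we go on from quasi-compactness to a spectral gap, and obtain density of stable ergodicity with no hypothesis other than non-invertibility.

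The next section contains the statements and their relation to earlier work. The proofs follow in the same order. The random perturbations that we use are constructed in the appendix.

\section{Main results}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $d\ge2$, scaled so that its volume $m$ is a probability measure. Fix $r\in\{2,3,\dots,\infty\}$. We write $\cC^r$ for the space of $C^r$ local diffeomorphisms $f:M\to M$ with the $C^r$ topology, and $\cC^r_m$ for the closed subspace of those preserving $m$. Both are Baire spaces. We put $Jf=|\det Df|$ and denote by $\deg f$ the number of preimages of a point. The Perron-Frobenius operator is
\[
P_fu(q)=\sum_{p\in f^{-1}(q)}\frac{u(p)}{Jf(p)}.
\]

Let $X$ be the unit cotangent bundle of $M$, with its natural probability measure. For $s\ge0$ and $z=(q,\xi)\in X$, consider the sum introduced in \cite{T23},
\begin{equation}\label{eq:b}
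b^s(z;f)=\sum_{p\in f^{-1}(q)}\frac{1}{Jf(p)\,|(D_pf)^*\xi|^s}.
\end{equation}
We use its maximum, its average and its largest possible term:
\begin{gather*}
B^s(f)=\max_{z\in X}b^s(z;f),\qquad A^s(f)=\int_X b^s(z;f)\,dz,\\
T^s(f)=\max_{p\in M}\frac{\|(D_pf)^{-1}\|^s}{Jf(p)}.
\end{gather*}
Their growth rates are
\begin{gather*}
\rho_s(f)=\lim_{n\to\infty}B^s(f^n)^{1/n},\qquad
\alpha_s(f)=\limsup_{n\to\infty}A^s(f^n)^{1/n},\\
\theta_s(f)=\lim_{n\to\infty}T^s(f^n)^{1/n}.
\end{gather*}
Since $B^s$ and $T^s$ are sub-multiplicative under composition, the two limits exist and are infima. Hence $\rho_s$ and $\theta_s$ are upper semi-continuous in the $C^1$ topology. Clearly $\max\{\theta_s,\alpha_s\}\le\rho_s$.

\begin{Definition}[\cite{T23}]
For $\mu>0$, a map $f\in\cC^r$ is \emph{$\mu$-virtually expanding} if $\rho_{2\mu}(f)<1$. It is \emph{virtually expanding} if this holds for some $\mu>0$, and \emph{volume-expanding} if $\theta_0(f)<1$.
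\end{Definition}

For $C^\infty$ maps, Tsujii bounded the essential spectral radius of $P_f$ on the Sobolev space $H^\mu(M)$ by $\sqrt{\rho_{2\mu}(f)}$. We first show that the bound is exact and holds in finite smoothness.

\begin{Theorem}\label{th:A}
Let $f\in\cC^r$ and let $\mu$ be a real number with $0<\mu\le r-1$. The essential spectral radius of $P_f$ on $H^\mu(M)$ equals $\sqrt{\rho_{2\mu}(f)}$. In particular, $P_f$ is quasi-compact on $H^\mu(M)$ if and only if $f$ is $\mu$-virtually expanding.
\end{Theorem}

The next theorem is the principal result of the paper.

\begin{Theorem}\label{th:B}
Let $\cF$ be either $\cC^r$ or $\cC^r_m$.
\begin{enumerate}
\item For $f$ in a residual subset of $\cF$ we have
\[
\rho_s(f)=\max\{\theta_s(f),\alpha_s(f)\}\quad\text{for all }s>0.
\]
\item For every $\mu>0$, the $\mu$-virtually expanding maps in $\cF$ form a $C^1$ open and $C^r$ dense subset of $\{f\in\cF\mid\theta_{2\mu}(f)<1\}$.
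\item The virtually expanding maps in $\cF$ form a $C^1$ open and $C^r$ dense subset of the volume-expanding maps in $\cF$.
\end{enumerate}
\end{Theorem}

The condition $\theta_{2\mu}(f)<1$ says that, for some $n\ge 1$,
\begin{equation}\label{eq:cond}
\|(D_pf^n)^{-1}\|^{2\mu}<Jf^n(p)\quad\text{for all }p\in M.
\end{equation}
A volume-expanding map satisfies it for all small $\mu>0$.

\begin{Example}
Let $L$ be a linear endomorphism of $\mathbb{T}^d$ with $|\det L|\ge2$, and let $\lambda$ be the least modulus of its eigenvalues. Then $\rho_s(L)=\lambda^{-s}$ and $\theta_s(L)=\lambda^{-s}/|\det L|$. If $\lambda\le1$, the map $L$ is not virtually expanding, so exceptional maps in Theorem \ref{th:B} do exist. But whenever $\lambda^{2\mu}|\det L|>1$, the $\mu$-virtually expanding maps are open and dense in a $C^1$ neighborhood of $L$. For $L(x,y)=(2x,y)$ this applies to every $\mu>0$.
\end{Example}

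\begin{Remark}
The closest genericity results that we know concern partially hyperbolic surface endomorphisms \cite{T05} and solenoidal skew products \cite{T01,AGT,BB,GPU}. They rest on transversality of unstable directions. For skew products with linear contraction in the fibers, \eqref{eq:cond} is the condition for Sobolev regularity that appears in \cite{AGT,BB}. From \cite{T01,T05,AGT} we borrow the idea of perturbing many inverse branches independently. Lowering a semi-continuous quantity by perturbation is also a familiar strategy; see \cite{Bochi}. Our argument combines the two and needs no invariant cone field.
\end{Remark}

\begin{Corollary}
Let $0<\mu\le r-1$. The operator $P_f$ is quasi-compact on $H^\mu(M)$ for an open and dense subset of the maps $f\in\cC^r$ satisfying \eqref{eq:cond} for some $n$, and for no other map. Each map in this subset has finitely many absolutely continuous ergodic probability measures, their densities lie in $H^\mu(M)$, and their basins cover $m$-almost all of $M$. In particular these properties hold, with some $\mu>0$, on an open and dense set of volume-expanding maps.
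\end{Corollary}

\begin{proof}
The claims on quasi-compactness follow from Theorems \ref{th:A} and \ref{th:B}. The consequences for invariant measures are standard (compare \cite{T23}), and we recall the argument. By \eqref{eq:LY} below, $P_f$ is power bounded on $H^\mu(M)$. So the averages $\frac1n\sum_{j<n}P_f^j$ converge to a projection onto a finite dimensional space $V\subset H^\mu(M)$. By density they converge strongly on $L^1(M)$, with the same range. Let $\varphi$ be the limit for the constant function $1$. If $f^{-1}(Z)=Z$, then $\one_Z\varphi\in V$. Hence $\varphi m$ has finitely many ergodic components, with densities in $V$. Now let $Z$ be the complement of the union of their basins. Then $m(Z)=\int_ZP_f^j1\,dm$ for all $j$, so $m(Z)=\int_Z\varphi\,dm=0$ by Birkhoff's theorem. This also excludes any further absolutely continuous ergodic measure.
\end{proof}

Quasi-compactness alone does not give ergodicity. For volume-preserving maps we obtain it by a second perturbation argument.

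\begin{Theorem}\label{th:C}
There is an open and dense subset of $\{f\in\cC^r_m\mid\deg f\ge2\}$ on which
\[
\Big\|P_f^nu-\int u\,dm\Big\|_{H^\mu}\le C\kappa^n\|u\|_{H^\mu}
\quad\text{for all $u\in H^\mu(M)$ and $n\ge0$,}
\]
with locally uniform constants $\mu>0$, $C>0$ and $\kappa<1$. In particular, the maps in this subset are exponentially mixing and stably ergodic in $\cC_m^r$.
\end{Theorem}

\begin{Remark}
Open classes of stably ergodic endomorphisms that are not expanding were constructed by Andersson, Carrasco and Saghin \cite{ACS} and by Andersson \cite{And}. The ``collectively expanding'' maps of \cite{And} are shown there to be virtually expanding. For random volume-preserving diffeomorphisms, DeWitt and Dolgopyat \cite{DD} proved an analogue of Tsujii's theorem, and DeWitt, Dolgopyat and Zhang \cite{DDZ} deduced ergodicity under an additional gap condition. The latter paper also reports a low regularity version of \cite{DD}. All these results rely on some form of expansion on average, whereas Theorem \ref{th:C} applies near every non-invertible map in $\cC^r_m$.
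\end{Remark}

\section{Proof of Theorem \ref{th:A}}
The upper bound comes from the Cauchy-Schwarz inequality, as in \cite{T23}. To avoid pseudo-differential calculus we linearize the map on small balls, in the spirit of \cite{BG}.

Let $g\in\cC^r$, $B=B^{2\mu}(g)$ and $k=\lceil\mu\rceil\le r-1$. In this section $C_0$ denotes constants depending only on $M$ and $\mu$. Constants $C$ may also depend on $g$ and on the charts and cut-off functions, but not on $u$. We write $Y\lesssim Y'$ for $Y\le C_0Y'+C\|u\|_{L^2}^2$, and $Y\approx Y'$ if also $Y'\lesssim Y$. For a function $v$ on $\real^d$ with unitary Fourier transform $\hat v$, put $[v]^2=\int|\xi|^{2\mu}|\hat v(\xi)|^2d\xi$. We use two standard facts.
\begin{itemize}
\item[(S1)] If finitely many real $C^k$ functions satisfy $\sum_i\chi_i^2=1$ on $M$, then $\sum_i\|\chi_iu\|_{H^\mu}^2\approx\|u\|_{H^\mu}^2$.
\item[(S2)] Let $\psi$ be a $C^{k+1}$ embedding of an open subset of $\real^d$ into $M$ with $\|(D\psi)^{\pm1}\|\le2$. For $u$ supported in a fixed compact subset of its image, $[J\psi\cdot u\circ\psi]^2\approx\|u\|_{H^\mu}^2$.
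\end{itemize}
To see that the constants have the stated dependence, write $\mu=k-1+t$ and work in a fixed atlas. Up to a factor $C_0$, the top order part of the squared norm is $\int|D^kv|^2$ if $t=1$, and
\[
\iint\frac{|D^{k-1}v(x)-D^{k-1}v(y)|^2}{|x-y|^{d+2t}}\,dx\,dy
\]
if $t<1$. Expand by the Leibniz and chain rules. The terms where a derivative or a difference falls on $\chi_i$, $J\psi$ or $D\psi$ are bounded by $C\|u\|_{H^{k-1}}^2$, and so is the part of the double integral away from the diagonal. They are absorbed by the inequality $\|u\|_{H^{k-1}}^2\le\varepsilon\|u\|_{H^\mu}^2+C_\varepsilon\|u\|_{L^2}^2$. The remaining terms are controlled by $\sum\chi_i^2=1$ and $\|(D\psi)^{\pm1}\|\le2$ alone.

Fix $q\in M$ with preimages $p_j$, and identify the tangent spaces at these points isometrically with $\real^d$. Put $L_j=D_{p_j}g$ and $J_j=Jg(p_j)$. Let $\psi=\exp_q$ on a ball $U$ about $0$, and $\psi_j=g_j^{-1}\circ\psi\circ L_j$ on $L_j^{-1}U$, where $g_j^{-1}$ is the inverse branch with value $p_j$ at $q$. All these maps have derivative $I$ at $0$, so (S2) applies to them if $U$ is small. For $u$ supported in $g^{-1}(\psi(\frac12U))$, set
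\[
v_j=J\psi_j\cdot u\circ\psi_j,\qquad v=J\psi\cdot(P_gu)\circ\psi.
\]
Since $g\circ\psi_j=\psi\circ L_j$, we have $v=\sum_jJ_j^{-1}v_j\circ L_j^{-1}$, that is, $\hat v(\xi)=\sum_j\hat v_j(L_j^*\xi)$. Therefore
\[
|\xi|^{2\mu}|\hat v(\xi)|^2\le
\Big(\sum_j\frac{|\xi|^{2\mu}}{J_j|L_j^*\xi|^{2\mu}}\Big)
\sum_jJ_j|L_j^*\xi|^{2\mu}|\hat v_j(L_j^*\xi)|^2 .
\]
Integration gives $[v]^2\le B\sum_j[v_j]^2$.

Take smooth functions $\chi_i$ with $\sum\chi_i^2=1$, each supported in one of the sets $\psi(\frac12U)$. Let $\chi_{ij}$ be the part of $\chi_i\circ g$ on the $j$-th sheet. Then $\sum\chi_{ij}^2=1$ and, for smooth $u$,
\[
\|P_gu\|_{H^\mu}^2\lesssim\sum_i\|\chi_iP_gu\|_{H^\mu}^2
\lesssim B\sum_{i,j}\|\chi_{ij}u\|_{H^\mu}^2\lesssim B\|u\|_{H^\mu}^2.
\]
Using $\|u\|_{L^2}\le\varepsilon\|u\|_{H^\mu}+C_\varepsilon\|u\|_{L^1}$, we obtain
\begin{equation}\label{eq:upper}
\|P_gu\|_{H^\mu}\le C_0\sqrt{B^{2\mu}(g)}\,\|u\|_{H^\mu}+C\|u\|_{L^1}.
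\end{equation}
We apply this to $g=f^n$. As $H^\mu(M)$ embeds compactly in $L^1(M)$, Hennion's theorem \cite{Hen} bounds the essential spectral radius by the limit of the $n$-th roots of the leading coefficients, which is $\sqrt{\rho_{2\mu}(f)}$.

For the lower bound, choose $(q,\xi)\in X$ where $b^{2\mu}(\,\cdot\,;g)$ is maximal, and put $\eta_j=L_j^*\xi$. Take $\chi\in C_c^\infty(\frac12U)$ with $\|\chi\|_{L^2}=1$, and let $u_\lambda$ be the function that corresponds to
\[
v_j(x)=\lambda^{-\mu}|\eta_j|^{-2\mu}\chi(L_jx)e^{i\lambda\eta_j\cdot x}.
\]
Then $v(x)=B\lambda^{-\mu}\chi(x)e^{i\lambda\xi\cdot x}$. As $\lambda\to\infty$, we have $\sum_j[v_j]^2\to B$, $[v]^2\to B^2$ and $\|u_\lambda\|_{L^2}\to0$. The $\deg g$ pieces of $u_\lambda$ have fixed disjoint compact supports, so (S1) and (S2) give
\[
\limsup\|u_\lambda\|_{H^\mu}^2\le C_0B,\qquad
\liminf\|P_gu_\lambda\|_{H^\mu}^2\ge C_0^{-1}B^2.
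\]
Moreover $u_\lambda\to0$ weakly in $H^\mu(M)$. Hence the distance from $P_g$ to the compact operators is at least $C_0^{-1}\sqrt B$. Taking $g=f^n$ and $n$-th roots, we get the asserted formula.

Since $P_f$ preserves integrals and does not increase the $L^1$ norm, its spectral radius is at least $1$ and its eigenvalues have modulus at most $1$. So it is quasi-compact exactly when its essential spectral radius is less than $1$. This proves Theorem \ref{th:A}.

For later use, suppose that $\rho_{2\mu}(f)<1$. For fixed $n$ and for $g$ close to $f$, we can write $g^n=f^n\circ h$ with a diffeomorphism $h$ that is $C^r$ close to the identity. The operator $P_h$ is isometric on $L^1(M)$ and has norm at most $C_0$ on $H^\mu(M)$. Thus \eqref{eq:upper} for a large iterate $f^n$ gives a similar inequality for $g^n$ with leading coefficient $1/2$. By iteration there are $C$ and $\kappa_0<1$ such that, for all $g$ near $f$ and all $n\ge0$,
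\begin{equation}\label{eq:LY}
\|P_g^nu\|_{H^\mu}\le C\kappa_0^n\|u\|_{H^\mu}+C\|u\|_{L^1}.
\end{equation}

\section{Proof of Theorem \ref{th:B}}
We fix $s>0$ and omit it from $b^s$, $B^s$, $A^s$ and $T^s$. The theorem will follow from the next statement.

\begin{Proposition}
Let $\cU\subset\cF$ be a non-empty open set. Suppose that there are $K,\gamma>0$ such that $T(g^n)\le K\gamma^n$ and $A(g^n)\le K\gamma^n$ for all $g\in\cU$ and $n\ge1$. Then $\inf_{g\in\cU}\rho_s(g)\le\gamma$.
\end{Proposition}

The idea is as follows. Take a map that almost minimizes $\rho_s$ on $\cU$, and perturb it at random on a small scale. If $\rho_s>\gamma$, the backward orbits that visit a given small ball carry only a small share of the sum \eqref{eq:b}. So different parts of the tree of preimages are almost independent, and very few of them can be far above the average at the same time. This lowers $\rho_s$ by a definite factor, which is impossible.

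A local diffeomorphism $g$ induces a map $\tilde g$ and a weight $w_g$ on $X$ by
\[
\tilde g(p,\eta)=\Big(g(p),\frac{((D_pg)^*)^{-1}\eta}{|((D_pg)^*)^{-1}\eta|}\Big),\qquad
w_g(p,\eta)=\frac{|((D_pg)^*)^{-1}\eta|^s}{Jg(p)}.
\]
We have $T(g)=\max w_g$ and
\begin{equation}\label{eq:paths}
b(z_0;g^n)=\sum w_g(z_1)\cdots w_g(z_n),
\end{equation}
where the sum is over the backward orbits $z_1,\dots,z_n$, with $\tilde g(z_j)=z_{j-1}$. The product in \eqref{eq:paths} equals $w_{g^n}(z_n)$. We write $\ball(x,\delta)$ for open balls. The following lemma is proved in the appendix.

\begin{Lemma}
Let $k\ge2$ be an integer and $Q=[-1,1]^{d^2+d-1}$. There is $c>0$ such that, for every small $\delta>0$, there are a finite set $\Gamma\subset M$ and a smooth family of volume-preserving $C^\infty$ diffeomorphisms $h_\omega$, $\omega=(\omega_x)_{x\in\Gamma}\in Q^\Gamma$, with the following properties.
\begin{itemize}
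\item[(P1)] The map $h_\omega$ moves points by at most $\delta^2$, and it tends to the identity in $C^k$ as $\delta\to0$, uniformly in $\omega$.
\item[(P2)] The germ of $h_\omega$ at $p\in M$ depends only on the $\omega_x$ with $x\in\ball(p,6\delta)$.
\item[(P3)] If $\omega$ is uniformly distributed on $Q^\Gamma$, then for each $z\in X$ the law of $\tilde h_\omega(z)$ has a density bounded by $\delta^{-c}$.
\end{itemize}
\end{Lemma}

\begin{proof}[Proof of Proposition]
\emph{Step 1: the constants.}
We are free to shrink $\cU$. So we may assume that it is $C^k$ open in $\cF$ for a finite $k$ with $2\le k\le r$, and that all its maps have the same degree $\Delta$. We may also assume that there is $\Lambda\ge2$ such that, for $g\in\cU$ and $j\ge1$,
\begin{itemize}
\item[(a)] $\|(Dg)^{\pm1}\|\le\Lambda$;
\item[(b)] distinct points with the same image under $g^j$ are at distance at least $\Lambda^{-j}$;
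\item[(c)] $\log b(\,\cdot\,;g^j)$ is $\Lambda^j$-Lipschitz on $X$.
\end{itemize}
Indeed, (a) and the case $j=1$ of (b) hold locally uniformly in $g$, and they imply (b) for all $j$. On a small $C^2$ neighborhood, $\|(D\tilde g)^{-1}\|$ and $\|D\log w_g\|$ have a common bound $L\ge1$. The logarithm of each term in \eqref{eq:paths} for $g^j$ then has derivative at most $jL^{j+1}$ with respect to $z_0$, which gives (c).

Suppose that $\rho_*:=\inf_\cU\rho_s>\gamma$, and put $\sigma=\gamma/\rho_*<1$. With $c$ from the lemma, choose an integer $N\ge2$ and then a number $\rho>\rho_*$ so that
\begin{equation}\label{eq:const}
\Lambda^{6c}\sigma^{N-1}\le\frac1{e\Delta},\qquad \sigma\rho^{N+1}<\rho_*^{N+1}.
\end{equation}
Only now choose $f\in\cU$ with $\rho_s(f)<\rho$. The inequality $B(g^{n_0})<\rho^{n_0}$ holds for some $n_0$ on a $C^1$ neighborhood of $f$. After enlarging $K$, we therefore have
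\begin{equation}\label{eq:apriori}
B(g^j)\le K\rho^j,\qquad T(g^j)\le K(\sigma\rho)^j,\qquad A(g^j)\le K(\sigma\rho)^j
\end{equation}
for all $j\ge0$ and all $g\in\cU$ that are $C^1$ close to $f$.

Let $\ell$ be a large integer. All the constants above are independent of it. Put
\[
n=N\ell,\qquad\delta=\Lambda^{-6\ell},\qquad g_\omega=f\circ h_\omega^{-1},
\]
with $\omega$ uniformly distributed on $Q^\Gamma$. By (P1), every $g_\omega$ belongs to $\cU$ and satisfies \eqref{eq:apriori}. In Steps 2--4 we fix $z=(q,\xi)\in X$ and put $Y=f^{-\ell}(q)$. This is a $\Lambda^{-\ell}$-separated set of $\Delta^\ell$ points. How large $\ell$ must be will not depend on $z$.

\smallskip
\emph{Step 2: free sets of preimages.}
For $y,y'\in Y$, possibly equal, write $y\to y'$ if $\dist(f^j(y),y')\le\Lambda^{-4\ell}$ for some $1\le j\le\ell$. Call $S\subset Y$ \emph{free} if there are no $y,y'\in S$ with $y\to y'$. We claim that every subset of $Y$ with at least $4\ell^2$ elements contains a free set with $\ell$ elements.

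Suppose that $y\to y$ at time $j$, and let $j'$ be a multiple of $j$ in $[\ell,2\ell)$. By (a),
\[
\dist(f^{j'}(y),y)\le(1+\Lambda+\dots+\Lambda^{j'-1})\Lambda^{-4\ell}\le\Lambda^{-2\ell}.
\]
But $f^{j'}(y)$ is one of the points $q,f(q),\dots,f^{\ell-1}(q)$. By the separation of $Y$, at most $\ell$ points $y$ satisfy $y\to y$. Discard them, and regard the arrows between the remaining points as the edges of an undirected graph. Again by separation, at most $\ell$ arrows leave each point. So every subgraph has a vertex of degree at most $2\ell$, and by induction the graph can be properly colored with $2\ell+1$ colors. Each color class is free. Since $4\ell^2-\ell\ge(2\ell+1)\ell$, the claim follows.

\smallskip
\emph{Step 3: independence.}
For $y\in Y$ and $0\le j<\ell$, let $\phi_j$ be the local inverse of $f$ that sends $f^{j+1}(y)$ to $f^j(y)$. Define
\begin{equation}\label{eq:zy}
z_y(\omega)=(\tilde h_\omega\circ\tilde\phi_0)\circ(\tilde h_\omega\circ\tilde\phi_1)\circ\dots\circ(\tilde h_\omega\circ\tilde\phi_{\ell-1})(z).
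\end{equation}
By (a) and (P1), the base point is within $\Lambda^\ell\delta^2<\delta$ of $f^j(y)$ just after $\phi_j$ is applied, and also after the next $h_\omega$. So \eqref{eq:zy} is well defined. The points $z_y(\omega)$, $y\in Y$, are distinct, and hence they are all the preimages of $z$ under $\tilde g_\omega^\ell$. Thus
\begin{equation}\label{eq:split}
b(z;g_\omega^{\ell+n})=\sum_{y\in Y}w_{g_\omega^\ell}(z_y(\omega))\,b(z_y(\omega);g_\omega^n).
\end{equation}

Let $S$ be a free set with $\ell$ elements. The sets $\Gamma_y=\Gamma\cap\ball(y,7\delta)$, $y\in S$, are disjoint. Let $\omega^0$ be obtained from $\omega$ by setting the coordinates in these sets equal to $0$. By (P2), $h_\omega$ and $h_{\omega^0}$ have the same germ at each point at distance at least $13\delta$ from $S$. Consequently $g_\omega$ and $g_{\omega^0}$ have the same germ at each point outside
\[
W=\bigcup_{y\in S}\ball(y,14\delta).
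\]
Let $y\in S$. Since $S$ is free and $\Lambda^{-4\ell}>14\delta$, each $h_\omega$ in \eqref{eq:zy} other than the leftmost one can be replaced by $h_{\omega^0}$. So $z_y(\omega)=\tilde h_\omega(\zeta_y)$, where $\zeta_y$ depends only on $\omega^0$ and lies over $\ball(y,\delta)$. For given $\omega^0$, (P2) shows that $\tilde h_\omega(\zeta_y)$ is a function of the coordinates in $\Gamma_y$ alone. By (P3) we conclude that, \emph{conditionally on $\omega^0$, the points $z_y(\omega)$, $y\in S$, are independent and have densities bounded by $\delta^{-c}$}.

Markov's inequality, \eqref{eq:apriori} and \eqref{eq:const} give, for $y\in S$,
\[
\mathbb{P}\big(b(z_y(\omega);g_{\omega^0}^n)>\sigma^\ell\rho^n\,\big|\,\omega^0\big)
\le\frac{\delta^{-c}K(\sigma\rho)^n}{\sigma^\ell\rho^n}\le K(e\Delta)^{-\ell}.
\]
By conditional independence,
\begin{equation}\label{eq:prob}
\mathbb{P}\big(b(z_y(\omega);g_{\omega^0}^n)>\sigma^\ell\rho^n\text{ for all }y\in S\big)\le K^\ell(e\Delta)^{-\ell^2}.
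\end{equation}

\smallskip
\emph{Step 4: returning orbits.}
With $S$ as above, we show that for all $\omega$ and $y\in S$,
\begin{equation}\label{eq:return}
b(z_y(\omega);g_\omega^n)\le b(z_y(\omega);g_{\omega^0}^n)+K^3n\ell\,\sigma^\ell\rho^n.
\end{equation}
Expand the left-hand side as in \eqref{eq:paths}, and let $x_j$ be the base point of $z_j$. If $x_1,\dots,x_n\notin W$, the orbit is also a backward orbit for $g_{\omega^0}$, with the same weight. Such orbits contribute at most the first term on the right.

Every other orbit has $x_j\in\ball(y',14\delta)$ for some $1\le j\le n$ and $y'\in S$. Suppose that $j\le\ell$, and let $x'$ be the base point of $z_{y'}(\omega)$. Then $\dist(x_j,x')<15\delta$, the point $g_\omega^j(x_j)=x_0$ is within $\delta$ of $y$, and $g_\omega^j(x')$ is within $\delta$ of $f^j(y')$. So
\[
\dist(f^j(y'),y)\le17\Lambda^\ell\delta<\Lambda^{-4\ell},
\]
although $S$ is free. Hence $j>\ell$.

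Fix such $j$ and $y'$. By (b), $g_\omega^\ell$ is injective on $\ball(y',14\delta)$. So, given $z_{j-\ell}$, there is at most one choice of $z_{j-\ell+1},\dots,z_j$. The total weight of these orbits is therefore at most
\[
B(g_\omega^{j-\ell})\,T(g_\omega^\ell)\,B(g_\omega^{n-j})\le K^3\sigma^\ell\rho^n.
\]
There are at most $n\ell$ pairs $(j,y')$, and \eqref{eq:return} follows.

\smallskip
\emph{Step 5: conclusion.}
Given $z$ and $\omega$, call $y\in Y$ \emph{bad} if
\[
b(z_y(\omega);g_\omega^n)>(1+K^3n\ell)\sigma^\ell\rho^n.
\]
If at least $4\ell^2$ points are bad, Step 2 gives a free set of $\ell$ bad points. The family of free sets with $\ell$ elements does not depend on $\omega$, and it has at most $\Delta^{\ell^2}$ members. By \eqref{eq:prob} and \eqref{eq:return}, this event has probability at most $K^\ell e^{-\ell^2}$. Outside it, we separate the bad terms in \eqref{eq:split} and use \eqref{eq:apriori} to get
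\begin{equation}\label{eq:gain}
\begin{aligned}
b(z;g_\omega^{\ell+n})&\le K\rho^\ell(1+K^3n\ell)\sigma^\ell\rho^n+4\ell^2\,K(\sigma\rho)^\ell\,K\rho^n\\
&\le C\ell^2(\sigma\rho^{N+1})^\ell,
\end{aligned}
\end{equation}
where $C$ is independent of $\ell$ and $z$.

Take a $\Lambda^{-(\ell+n)}$-dense subset of $X$ with $O(\Lambda^{(2d-1)(N+1)\ell})$ points. This number times $K^\ell e^{-\ell^2}$ tends to $0$. So for large $\ell$ there is one $\omega$ for which \eqref{eq:gain} holds at all these points. By (c) and \eqref{eq:const},
\[
B(g_\omega^{(N+1)\ell})\le eC\ell^2(\sigma\rho^{N+1})^\ell<\rho_*^{(N+1)\ell}
\]
when $\ell$ is large. Thus $\rho_s(g_\omega)<\rho_*$, which contradicts $g_\omega\in\cU$.
\end{proof}

We now prove claim (1) of Theorem \ref{th:B}. For a positive integer $K$ and rational numbers $0<\gamma<\gamma'$, consider the set
\[
\{g\in\cF\mid\rho_s(g)\ge\gamma'\text{ and }\max\{T(g^n),A(g^n)\}\le K\gamma^n\text{ for all }n\ge1\}.
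\]
It is closed because $\rho_s$ is upper semi-continuous, and it has empty interior by the proposition. These countably many sets cover $\{\rho_s>\max\{\theta_s,\alpha_s\}\}$. So the equality in (1) holds on a residual set for all rational $s>0$. For a fixed map $f$, the logarithms of the three rates are Lipschitz in $s\ge0$, with constant $\log\max\|(Df)^{\pm1}\|$. Hence the equality extends to all $s>0$.

For the other claims we show that
\begin{equation}\label{eq:compare}
\theta_0\le\theta_s^{d/(s+d)},\qquad\alpha_s\le\theta_s^{s/(s+d)}.
\end{equation}
By a change of variables, $A(g)=\int_MI_s(D_pg)\,dm(p)$, where $I_s(L)$ is the mean of $|L^*\xi|^{-s}$ over the unit sphere. Put $J=|\det L|$ and $t=\|L^{-1}\|^s/J$. Since $\|L^{-1}\|\ge J^{-1/d}$, we have $J^{-1}\le t^{d/(s+d)}$. Computing the volume of the ellipsoid $\{|L^*\xi|\le1\}$ in polar coordinates gives $I_d(L)=J^{-1}$. If $s\le d$, Jensen's inequality yields $I_s(L)\le J^{-s/d}\le t^{s/(s+d)}$. If $s\ge d$, then
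\[
I_s(L)\le\|L^{-1}\|^{s-d}J^{-1}=t^{(s-d)/s}J^{-d/s}\le t^{s/(s+d)}.
\]
Applying these bounds to $L=D_pf^n$, we get \eqref{eq:compare}.

The set $\{\rho_{2\mu}<1\}$ is $C^1$ open and lies in the open set $\{\theta_{2\mu}<1\}$. By (1) and \eqref{eq:compare}, it contains a residual subset of the latter. This proves (2). By \eqref{eq:compare} and continuity in $s$, the set of volume-expanding maps is the union of the sets $\{\theta_{2\mu}<1\}$ over $\mu>0$. So (3) follows from (2).

\section{Proof of Theorem \ref{th:C}}
Let $\cU$ be a non-empty open set of maps of degree at least $2$ in $\cC_m^r$. We must find a non-empty open subset on which the estimate holds uniformly. For $g\in\cU$ we have $P_g1=1$, and hence $Jg>1$ everywhere. By Theorem \ref{th:B}(2), we may assume that all maps in $\cU$ are $\mu$-virtually expanding for a single $\mu\in(0,1)$.

\smallskip
\emph{Step 1: the peripheral spectrum.}
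For $g\in\cU$, let $\Pi_g$ be the spectral projection of $P_g$ on $H^\mu(M)$ for the eigenvalues of modulus $1$, and let $k(g)\ge1$ be its rank. These eigenvalues have no Jordan blocks, by \eqref{eq:LY}. The operator $U_gu=u\circ g$ is an isometry of $L^2(M)$ with adjoint $P_g$. So $U_g^nP_g^n$ is the conditional expectation with respect to $g^{-n}\mathcal B$, where $\mathcal B$ is the Borel $\sigma$-algebra. This orthogonal projection preserves the norm of every eigenfunction whose eigenvalue has modulus $1$, and hence fixes it. It follows that $U_g^nP_g^nu\to\Pi_gu$ in $L^2(M)$ for $u\in H^\mu(M)$.

By the reverse martingale theorem, $\Pi_g$ is the conditional expectation with respect to $\bigcap_ng^{-n}\mathcal B$. Modulo null sets, this $\sigma$-algebra is therefore generated by a partition into $k(g)$ atoms, whose indicator functions lie in $H^\mu(M)$. The preimages of the atoms are $k(g)$ disjoint non-null sets in the same $\sigma$-algebra, so $g^{-1}$ permutes the atoms.

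\smallskip
\emph{Step 2: stability.}
Choose $f\in\cU$ with minimal $k=k(f)$. As $g\to f$, we have $P_gu\to P_fu$ uniformly for continuous $u$. Since the operators are contractions on $L^1(M)$ and the unit ball of $H^\mu(M)$ is precompact there, $\|P_g-P_f\|_{H^\mu\to L^1}\to0$.

Under this condition and \eqref{eq:LY}, the theorem of Keller and Liverani \cite[Theorem 1, Corollaries 1 and 2]{KL} says the following. Let $\kappa\in(\kappa_0,1)$ be such that $P_f$ has no spectrum of modulus $\kappa$. Then, for $g$ near $f$, the spectral projection $\Pi_g'$ of $P_g$ for the spectrum of modulus greater than $\kappa$ has the same rank as $\Pi_f'$ and satisfies $\|P_g^n(1-\Pi_g')\|_{H^\mu}\le C\kappa^n$ with a uniform $C$. Moreover $\|\Pi'_g-\Pi'_f\|_{H^\mu\to L^1}\to0$.

We take $\kappa$ so close to $1$ that $\Pi_f'=\Pi_f$. By the minimality of $k$, we get $\Pi_g'=\Pi_g$ and $k(g)=k$ for $g$ near $f$. Thus
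\begin{equation}\label{eq:KL}
\|P_g^n(1-\Pi_g)\|_{H^\mu}\le C\kappa^n,\qquad
\lim_{g\to f}\|\Pi_g-\Pi_f\|_{H^\mu\to L^1}=0.
\end{equation}
It remains to prove that $k=1$.

Let $E_1,\dots,E_k$ be the atoms for $f$ and put $E_i^g=\{\Pi_g\one_{E_i}>1/2\}$. These sets are disjoint unions of atoms for $g$, and $m(E_i\triangle E_i^g)\to0$ as $g\to f$. So for $g$ near $f$ they are exactly the $k$ atoms for $g$. The value of $\Pi_g\one_{E_i}$ on $E_j^g$ is $m(E_i\cap E_j^g)/m(E_j^g)$. Therefore
\begin{equation}\label{eq:atoms}
\lim_{g\to f}\|\Pi_g\one_{E_i}-\one_{E_i^g}\|_{L^\infty}=0.
\end{equation}

\smallskip
\emph{Step 3: a local perturbation hardly moves the atoms.}
Put $\vartheta=\max(1/Jf)<1$ and $a=(1-\vartheta)/2$, and fix $j_0$ with $\sum_{j>j_0}\vartheta^j\le a/2$. Let $p$ be a point such that $f(p),\dots,f^{j_0}(p)$ are distinct. We claim that each $\one_{E_i}$ is almost everywhere constant near $p$.

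Take volume-preserving coordinates near $p$ (see the appendix) and a coordinate ball $O$ about $p$ such that $f(O),\dots,f^{j_0}(O)$ are disjoint. Let $O'$ be a smaller concentric ball. Take $\Lambda\ge2$ so that (b) of the previous section holds for $f$. For large $\ell$ put
\[
\delta=\Lambda^{-2\ell},\qquad\varepsilon=\delta^\ell,\qquad n=k!\,\ell^3.
\]
Let $\mathbf e$ be a coordinate vector, and let $v$ be a smooth divergence-free vector field supported in $\ball(0,4)$ and equal to $\mathbf e$ on $\ball(0,3)$. For $x\in O'$, let $h$ be the time-$\varepsilon$ map of the field $v((\,\cdot-x)/\delta)$, and put $g=f\circ h^{-1}$. The map $h$ is supported in the coordinate ball $W=\ball(x,4\delta)\subset O$, and it is the translation by $\varepsilon\mathbf e$ on $\ball(x,\delta)$. As $\ell\to\infty$, it tends to the identity in $C^\infty$. This convergence and all the estimates below are uniform in $x$.

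For $q\in M$, the weights $1/Jf^n(x_n)$ define a probability on the backward $f$-orbits $x_1,\dots,x_n$ of $x_0=q$. This is a Markov chain whose transition probabilities are at most $\vartheta$. Since $f^\ell$ is injective on $W$, the event $x_j\in W$ has probability at most $\vartheta^{\min\{j,\ell\}}$. By the choice of $O$, this event is possible for at most one $j\in\{1,\dots,j_0\}$. So $x_1,\dots,x_n$ meets $W$ with probability at most
\[
\vartheta+a/2+n\vartheta^\ell\le1-a.
\]
The orbits that avoid $W$ are backward $g$-orbits with the same weights. As $k!$ divides $n$, we have $f^{-n}(E_i)=E_i$ modulo null sets. Hence
\[
P_g^n\one_{E_i}\ge a\quad\text{almost everywhere on }E_i.
\]
On the other hand $P_g^n\Pi_g=\Pi_g$, and $\Pi_g\one_{E_i}\le a/2$ outside $E_i^g$ by \eqref{eq:atoms}. So $P_g^n(1-\Pi_g)\one_{E_i}\ge a/2$ on $E_i\setminus E_i^g$, and \eqref{eq:KL} gives $m(E_i\setminus E_i^g)\le C\kappa^n$. Both families are partitions, so
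\[
m(E_i\triangle E_i^g)\le C\kappa^n\quad\text{for all }i.
\]

Given $i$, take $i'$ with $E_i=f^{-1}(E_{i'})$, and then $i''$ with $E^g_{i''}=g^{-1}(E^g_{i'})$. We have $h(E_i)=g^{-1}(E_{i'})$. Since $g$ preserves $m$, it follows that $m(h(E_i)\triangle E_{i''})\le C\kappa^n$. As $h$ is the identity outside $W$, this forces $i''=i$ for large $\ell$. In particular
\[
\int_{\ball(x,\delta)}|\one_{E_i}(y+\varepsilon\mathbf e)-\one_{E_i}(y)|\,dy\le C\kappa^n.
\]
Covering $O'$ by $C\delta^{-d}$ such balls, we obtain
\[
\int_{O'}\frac{|\one_{E_i}(y+\varepsilon\mathbf e)-\one_{E_i}(y)|}{\varepsilon}\,dy
\le C\Lambda^{2d\ell+2\ell^2}\kappa^{\ell^3}\longrightarrow0\quad\text{as }\ell\to\infty.
\]
So the distributional derivatives of $\one_{E_i}$ vanish on $O'$, which proves the claim.

\smallskip
\emph{Step 4: conclusion.}
Let $\Sigma$ be the set of points with no neighborhood contained, modulo a null set, in a single $E_i$. Since $f$ is a local diffeomorphism and $f^{-1}$ permutes the atoms, $f^{-1}(\Sigma)\subset\Sigma$. Suppose that $\Sigma$ is not empty. Every point has at least two preimages, of which at most one is periodic. So $\Sigma$ contains a non-periodic point $q$. Take $p\in f^{-j_0}(q)\subset\Sigma$. The points $f(p),\dots,f^{j_0}(p)$ are distinct, for otherwise $q$ would be periodic. Step 3 then gives $p\notin\Sigma$, a contradiction. Thus $\Sigma$ is empty, and $k=1$ because $M$ is connected. Now $\Pi_gu=\int u\,dm$ for all $g$ near $f$, and \eqref{eq:KL} is the estimate of Theorem \ref{th:C}.

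\section{A concluding remark}
Our proof of Theorem \ref{th:B} starts from a map that almost minimizes $\rho_s$ on an open set. For this reason it gives genericity only in the topological sense. It does not show that virtual expansion holds for almost every parameter in a typical family, and it gives no bound on the first $n$ with $B^s(f^n)<1$. The perturbations have small supports, so the real-analytic case is not covered either. It would be interesting to settle these questions.

\appendix
\section{Random volume-preserving perturbations}
We prove the lemma. For each $x\in M$, take normal coordinates $y$ at $x$ and write $m=\varrho(y)\,dy$. Replacing $y_1$ by $\int_0^{y_1}\varrho(t,y_2,\dots,y_d)\,dt$, we get a volume-preserving chart $\psi_x$ from a fixed ball in $\real^d$ into $M$. It satisfies $\psi_x(0)=x$, its derivative at $0$ is an isometry, and its derivatives of each order are bounded uniformly in $x$.

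The divergence-free affine vector fields on $\real^d$ form a space of dimension $\nu=d^2+d-1$. Choose smooth divergence-free fields $v_1,\dots,v_\nu$, supported in $\ball(0,4)$, that agree on $\ball(0,3)$ with a basis of this space. This is possible because $d\ge2$: the contraction of a divergence-free field with the volume form is an exact $(d-1)$-form, and we can cut off a primitive. Let $\Phi_t$ be the time-one map of $\sum t_iv_i$.

The group $SL(d,\real)\ltimes\real^d$ acts transitively on the unit cotangent bundle of $\real^d$. So $t\mapsto\tilde\Phi_t(z)$ is a submersion at $t=0$ for every $z$ over the closed ball of radius $2$. By compactness, the inverse function theorem and Fubini's theorem, there are $\varepsilon_0>0$ and $C$, independent of such $z$, for which this map sends Lebesgue measure on $[-\varepsilon_0,\varepsilon_0]^\nu$ to a measure with density at most $C$.

For $x\in M$ and $t\in Q$, define a volume-preserving diffeomorphism $h_{x,t}$ by
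\[
h_{x,t}(\psi_x(\delta y))=\psi_x(\delta\,\Phi_{\delta^kt}(y))\quad\text{for }|y|<4,
\]
and as the identity elsewhere. For small $\delta$, it is supported in $\ball(x,5\delta)$, moves points by $O(\delta^{k+1})$, and is $O(\delta)$-close to the identity in $C^k$. If $t$ is uniformly distributed on $Q$ and $z$ lies over $\ball(x,3\delta/2)$, the law of $\tilde h_{x,t}(z)$ has density at most $C\delta^{-k\nu-d}$.

Let $\Gamma$ be a maximal $\delta$-separated subset of $M$. Define $h_\omega$ as the composition of the maps $h_{x,\omega_x}$, $x\in\Gamma$, in a fixed order. For $p\in M$, the number of points in $\Gamma\cap\ball(p,6\delta)$ is bounded independently of $p$ and $\delta$. The factors indexed by the other points are the identity on $\ball(p,\delta)$. By induction along the composition, a point of $\ball(p,\delta/2)$ is moved only by the former factors, and by at most $O(\delta^{k+1})\le\delta^2$ in total. So on $\ball(p,\delta/2)$ the map $h_\omega$ is the composition of these boundedly many factors. This proves (P1) and (P2).

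For (P3), let $z$ lie over $p$ and choose $x\in\Gamma$ with $\dist(x,p)\le\delta$. Fix all the coordinates other than $\omega_x$, and write $h_\omega=h''\circ h_{x,\omega_x}\circ h'$. The maps $h'$ and $h''$ are members of our family, with some coordinates equal to $0$. By (P1), the point $\tilde h'(z)$ lies over $\ball(x,3\delta/2)$, and the Jacobian of $\tilde h''$ is close to $1$ because $k\ge2$. So the conditional law of $\tilde h_\omega(z)$ has density at most $C\delta^{-k\nu-d}$. Integrating over the other coordinates, we obtain (P3) with $c=k\nu+d+1$.

\end{document}
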